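\documentclass[11pt]{amsart}
\usepackage[a4paper, margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bm}{\mathbf m}
\newcommand{\hh}{\mathsf h}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
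\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Branches at Infinity and Uniformity]{Branches at Infinity and Uniformity for Preperiodic Points on Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial map of $\C^2$ of degree $d\ge2$ which extends to an endomorphism of $\bP^2$. We prove that an irreducible curve is either preperiodic under $f$, or contains a number of preperiodic points bounded in terms of $d$ and the degree of the curve alone.

This settles the dynamical Manin--Mumford conjecture for regular polynomial endomorphisms of the plane, in uniform form and with no hypothesis on the dynamics at infinity. The main new tool is a non-Archimedean rigidity theorem, obtained by counting in two ways the critical points of $f$ on the iterates of the curve.
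\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\textbf{Conventions}. All fields have characteristic $0$. The letter $\kk$ denotes an algebraically closed field, complete for a non-trivial absolute value. Over $\kk$ we work in Berkovich spaces and use potential theory on curves as in \cite{BR10,Thu05}, with $dd^c\log|z|=\delta_0$ near $0$. We write $\|\cdot\|$ for the maximum norm and $h$ for the Weil height.

\subsection{Uniform bound on preperiodic points on curves}
A polynomial map $f$ of $\C^2$ of degree $d\ge2$ is \emph{regular} if it extends to an endomorphism of $\bP^2$ \cite{BJ00}. The set $\Prep(f)$ of points with finite orbit is Zariski dense in the plane and in every preperiodic curve \cite{Fak03}. Zhang's dynamical Manin--Mumford conjecture \cite{Zha95b} asks for the converse: a curve with infinitely many preperiodic points should be preperiodic. For general polarized maps the conjecture has to be amended \cite{GTZ11}. Its uniform version asks that, on all other curves, the number of preperiodic points be bounded independently of the map and the curve, once their degrees are fixed. Our main result proves this for all regular polynomial maps of the plane.

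\begin{theorem}\label{main}
For all integers $d\ge2$ and $\delta\ge1$ there is a constant $M=M(d,\delta)$ with the following property. If $f$ is a regular polynomial endomorphism of $\C^2$ of degree $d$ and $C\subset\C^2$ is an irreducible curve of degree $\delta$, then
\[
C\text{ is preperiodic}\quad\text{or}\quad|C\cap\Prep(f)|\le M.
\]
\end{theorem}

\begin{corollary}\label{cor}
An irreducible curve contains infinitely many preperiodic points of a regular polynomial endomorphism of $\C^2$ if and only if it is preperiodic.
\end{corollary}

Dujardin--Favre--Ruggiero \cite{DFR23} proved Corollary \ref{cor} for curves having a point at infinity which is not eventually superattracting, without a uniform bound. Gauthier--Taflin \cite[Corollary E]{GT26} obtained a uniform bound when $f$ lies in a dense Zariski open set depending on $\delta$, for all but boundedly many curves of degree $\delta$. Mavraki--Yap \cite{MY25} gave effective bounds for particular classes of maps. Theorem \ref{main} covers every map and every curve, and identifies the exceptions.

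More was known for \emph{split} maps $(P(x),Q(y))$. The conjecture is then due to Ghioca--Nguyen--Ye \cite{GNY19}; see also \cite{MSW23}. After work of DeMarco--Krieger--Ye \cite{DKY22}, Mavraki--Schmidt \cite{MS22} and DeMarco--Mavraki \cite{DM24}, the uniform bound was proved for the diagonal by Gong--Yap \cite{GY26} and for all curves by Ji--Yap \cite{JY26}. We use the theorem of Ji--Yap for one configuration, in which the map turns out to be split.

\subsection{Strategy of the proof}
\subsubsection{Branches at infinity}
By Noetherian induction it suffices to study the generic member of a family of pairs $(f,C)$. We give suitable weights to the coordinates, in the spirit of Favre--Jonsson \cite{FJ11}, so that some branch of $C$ meets the line at infinity at a non-exceptional point. Under iteration such a branch is either \emph{fast}, if it follows the orbit of that point to order comparable to $d^n$, or \emph{slow}, if it does so to order $k^n$ with $k<d$. At a superattracting point this dichotomy appears in \cite{DFR25}.

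A fast branch forces the degrees of the curves $f^n(C)$ to be bounded. In the superattracting case we show that $C$ has height zero, and then combine equidistribution with Lopes' characterization of polynomials \cite{Lop86}. Curves with an orbit of bounded degree are handled by a direct geometric argument.

\subsubsection{Degenerations and rigidity}
Suppose that $C$ has a slow branch and that the number of preperiodic points is unbounded in the family. We rescale the absolute values and pass to a limit, and we use a rigidity theorem in residue characteristic $0$ to reach a contradiction. This technique is that of Gong--Yap \cite{GY26} and Ji--Yap \cite{JY26}, based on the degenerations of Favre--Gong \cite{FG25}. We take the limit at all places at once, which gives a globally valued field in the sense of \cite{BDHS24}.

An energy estimate shows that at almost every limit place the map at infinity has potential good reduction. The product formula then determines exactly the distance from $f^n(C)$ to the center of its slow branch. If $f$ had bad reduction, $f^n(C)$ would have to meet the critical curve about $d^n$ times in a certain region, whereas the Riemann--Hurwitz formula allows only $O(k^n)$ such points. The second count is related to the work of Corvaja--Zannier on ramified covers of tori \cite{CZ13}. So $f$ has good reduction almost everywhere, which is impossible.

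\subsection{Further questions}
Our constant $M$ is not effective, and it would be interesting to know whether it can be taken polynomial in $d$ and $\delta$. It is also natural to ask for Theorem \ref{main} for curves in $\C^n$. Our energy estimate and our count of critical points both use that the hyperplane at infinity is a curve.

\section{Weighted dynamics and potentials}
\subsection{Weights}
Let $a\ge b\ge1$ be coprime, put $N=ab$, and give $x,y$ the weights $a,b$. A regular map $f=(P,Q)$ of degree $d$ is \emph{$(a,b)$-regular} if $a=b=1$, or if $a>b$, $P$ contains $x^d$, and $Q$ contains $y^d$ and has weighted degree $db$. In the second case the top weighted part of $P$ is a multiple of $x^d$. The iterates of $f$ are again $(a,b)$-regular, and $f$ extends to a polarized endomorphism of $\bP(a,b,1)$. For $z=(x,y)$ put
\[
\Lambda(z)=(x^b,y^a),\qquad\pi(z)=[x^b:y^a],\qquad|z|=\|\Lambda(z)\|^{1/N}.
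\]
The top weighted parts of $P,Q$ induce a homogeneous map $F$ of degree $d$ with $\Res F\ne0$, and
\begin{equation}\label{top}
\Lambda(f(z))=F(\Lambda(z))+O(|z|^{Nd-1})\qquad(|z|\to\infty).
\end{equation}
Let $g$ be the induced map of the line at infinity $\Pi\simeq\bP^1$. Over $\kk$ we define
\[
G=\lim d^{-n}\log^+\|\Lambda\circ f^n\|,\qquad H=\lim d^{-n}\log\|F^n\|.
\]
Then $G\circ f=dG$, the set $\cK=\{G=0\}$ consists of the points with bounded orbit, and $G-H\circ\Lambda\to0$ at infinity.

\subsection{Potentials on the line at infinity}
Let $\mu$ be the equilibrium measure of $g$ and $\cJ$ its support. Put $\rho=\log|\Res F|/(d(d-1))$ and
\[
\kappa([Z],[Z'])=\log|Z\wedge Z'|-H(Z)-H(Z')+\rho .
\]
This is the negative of the Arakelov--Green function of $g$. For a measure $\sigma$ put $u_\sigma=\int\kappa(\cdot,p)\,d\sigma(p)$. We use the following facts \cite[Chapters 8 and 10]{BR10}.
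\begin{enumerate}
\item[(P1)] $\kappa$ is symmetric, bounded above and upper semicontinuous, and it is continuous in each variable with values in $[-\infty,\infty)$.
\item[(P2)] For a probability measure $\sigma$ one has $dd^cu_\sigma=\sigma-\mu$ and $\int u_\sigma\,d\mu=0$. Moreover $u_\mu=0$, $u_{g^*\sigma}=u_\sigma\circ g$, and $u_{g_*\sigma}(p)=\sum_{g(p')=p}u_\sigma(p')$.
\item[(P3)] The energy $-\int u_\sigma\,d\sigma$ of a probability measure is non-negative, and it vanishes only for $\sigma=\mu$.
\item[(P4)] If $\mu$ has an atom, then $\kk$ is non-Archimedean and $g$ has potential good reduction. In a coordinate with good reduction, $\kappa$ is the logarithm of the chordal distance $\dist$.
\end{enumerate}

\subsection{Local heights of curves}
Let $C$ be an irreducible affine curve and $\bar C$ its smooth projective model. The \emph{ends} of $C$ are the points $\gamma$ of $\bar C$ at infinity. In a local parameter $\tau$ at $\gamma$ write
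\[
\Lambda\circ f^n=\tau^{-A_n}(Z_n+O(\tau)),\qquad A_n=d^nA,\quad Z_n=F^n(Z).
\]
Put $q_n=[Z_n]$, and let $B_n\in[1,\infty]$ be the order to which $\pi\circ f^n$ takes the value $q_n$ at $\gamma$. We call $q=q_0$ the \emph{center} of $\gamma$ and write $B=B_0$. When the ends are numbered $\gamma_i$, we write $A_i,Z_{n,i},q_{n,i}$ and so on.

Put $\cE(C)=\int_{\bar C}G\,dd^cG\ge0$. It vanishes exactly when $G$ is harmonic on $\bar C\setminus\cK$ away from the ends. Over a number field, $\bar L=(\sum A_i\gamma_i,G)$ is a semipositive adelic divisor on $\bar C$ \cite{Zha95b}. With $n_v$ the normalized local degrees,
\begin{equation}\label{self}
\bar L^2=\sum_vn_v\cE_v(C)+\sum_iA_i\hat h_g(q_i).
\end{equation}

Let $\Phi_n$ be the equation of the plane cycle $(\Lambda\circ f^n)_*C$, normalized so that its top form is $\prod_i(Z_{n,i}\wedge\cdot)^{d^nA_i}$.

\begin{lemma}\label{chow}
One has $d^{-2n}\log\|\Phi_n\|=\cE(C)+\sum A_iH(Z_i)+O(d^{-n})$. The implied constant depends only on the degrees and weights, and on upper bounds for $|\Res F|^{-1}$ and the coefficients of $f$.
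\end{lemma}
\begin{proof}
Let $G'$ be $G$ or $G_n=d^{-n}\log^+\|\Lambda\circ f^n\|$, and put
\[
\ell(G')=\int G'\,dd^cG'+\sum A_i\,(G'+A_i\log|\tau|)(\gamma_i).
\]
Then $\ell(G)=\cE(C)+\sum A_iH(Z_i)$. Integration by parts gives $\ell(G_n)-\ell(G)=\int(G_n-G)\,dd^c(G_n+G)=O(d^{-n})$. By Jensen's formula in two variables, $d^{2n}\ell(G_n)$ is the logarithm of the Gauss norm of $\Phi_n$, or of its Mahler measure in the Archimedean case. This differs from $\log\|\Phi_n\|$ by $O(d^n)$.
\end{proof}

The next lemma replaces for us the quantitative Zhang inequality of \cite{MY25}.

\begin{lemma}\label{interp}
Let $\Phi$ be the equation of an irreducible plane curve of degree $\delta$ over $\Qb$ containing more than $4\delta^2$ points of height at most $\eta$. Then $h(\Phi)\le c\,\delta(\eta+1)$ for an absolute constant $c$.
\end{lemma}
\begin{proof}
Polynomials of degree at most $4\delta$ form a space of dimension $D>2(4\delta^2+1)$. Those vanishing at $4\delta^2+1$ of the points form a subspace of dimension at least $D/2$ and height at most $(4\delta^2+1)(4\delta\eta+\log D)$. By the absolute Siegel lemma \cite{Zha95a,DP99}, a subspace of dimension $m$ and height $\eta'$ contains a non-zero vector of height at most $\eta'/m+O(1+\log m)$. We get a polynomial of height $O(\delta(\eta+1))$, which is divisible by $\Phi$ by B\'ezout's theorem. Gelfond's inequality concludes.
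\end{proof}

\section{Branches at infinity}
\subsection{Choice of the weights}
A point of $\Pi$ is \emph{exceptional} if its backward orbit under $g$ is finite.

\begin{lemma}\label{weights}
Let $f$ be regular and $C$ irreducible, over an algebraically closed field. After replacing $f$ by $f^2$ and making a linear change of coordinates, one of the following holds:
\begin{enumerate}
\item $f$ is $(a,b)$-regular for some weights, and some end of $C$ has a non-exceptional center for these weights;
\item $f$ is split;
\item $\deg f^n(C)$ is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that for the weights $(1,1)$ all centers are exceptional. They are then totally invariant under $f^2$. Place one of them at $[1:0]$, and the other one, if it exists, at $[0:1]$. The homogeneous part of degree $d$ of $Q$ is a multiple of $y^d$, and $P$ contains $x^d$. Let $s_0\in[0,1)$ be the maximum of $0$ and of the ratios $i/(d-j)$ over the monomials $x^iy^j\ne y^d$ of $Q$. For an end $\gamma$ at $[1:0]$ put $s_\gamma=\ord_\gamma y/\ord_\gamma x<1$ and $s=\max(s_0,s_\gamma)$.

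Suppose $s=b/a>0$, so that $a\ge2$. Then $f$ is $(a,b)$-regular. In the coordinate $t=y^a/x^b$, the center $t_0$ of $\gamma$ is finite, and $g$ is a polynomial of the form
\begin{equation}\label{gpoly}
g(t)=c\,t^d\Big(\sum_ic_it^{-i}\Big)^a,
\end{equation}
where $\sum c_ix^{bi}y^{d-ai}$ is the top part of $Q$. If $t_0$ were exceptional, then $g=t_0+c'(t-t_0)^d$. For $t_0\ne0$ this polynomial has simple non-zero roots, contrary to \eqref{gpoly}. For $t_0=0$ we get $s_0<s$, so $s=s_\gamma$ and $t_0\ne0$. Hence (1) holds.

Otherwise $Q=Q(y)$, and $y$ is bounded at all ends centered at $[1:0]$. If there is no other end, then $C$ is a horizontal line and (3) holds. If there is an end at $[0:1]$, the same argument with $x,y$ exchanged gives either (1) or $P=P(x)$.
\end{proof}

\subsection{Slow and fast ends}
Let $f$ be $(a,b)$-regular, and let $k_n$ be the local degree of $g$ at $q_n$. By \eqref{top},
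\begin{equation}\label{rec}
B_{n+1}=k_nB_n\ \text{ if }k_nB_n<A_n/N,\qquad B_{n+1}\ge A_n/N\ \text{ otherwise.}
\end{equation}
Replace $f$ by an iterate and $C$ by an image. We can arrange that each center is fixed or has an infinite orbit without critical points, and that distinct centers have distinct images under all iterates. Then $k_n=k$ does not depend on $n$.

\begin{definition}
An end is \emph{exceptional} if $k=d$. It is \emph{slow} if $k<d$ and $kB<A/N$. It is \emph{fast} if $k<d$ and $kB_n\ge A_n/N$ for all $n$. The pair $(f,C)$ is \emph{prepared} if it is arranged as above and every end is of one of these three kinds.
\end{definition}

By \eqref{rec}, a slow end has $B_n=k^nB$ and its images are slow, while an exceptional end has $B_n\to\infty$. An end with $k<d$ that is not fast has a slow image. So the pair becomes prepared after one more replacement of $C$ by an image. An end is exceptional exactly when its center is.

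\subsection{Families and orbits of bounded degree}
A \emph{family} is a pair $(f,C)$ over the coordinate ring $\cO$ of a smooth, affine, geometrically irreducible variety $S$ over a number field, with regular maps and geometrically irreducible curves as fibers. We call it \emph{uniform} if there are $M$ and a dense open $S^\circ\subset S$ such that, for $s\in S^\circ(\C)$, the curve $C_s$ is preperiodic or has at most $M$ preperiodic points. This property is unchanged if we shrink $S$, pass to a finite cover, conjugate, replace $f$ by an iterate, or replace $C$ by an image.

Adjectives such as slow or prepared refer to the generic fiber. We may always assume that $\bar C\to S$ is smooth, that the ends are disjoint sections with local parameters $\tau$, that the vectors $Z_i$ vanish nowhere, and that $\Res F\in\cO^\times$. All Laurent coefficients at the ends then lie in $\cO$, and so do the coefficients of $\Phi_n$.

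\begin{proposition}\label{bounded}
If $\deg f^n(C)$ is bounded on the generic fiber, then the family is uniform.
\end{proposition}
\begin{proof}
We may assume that the generic curve is not preperiodic. Let $\Delta$ be a common multiple of the degrees, and let $\Gamma_n$ be the multiple of $f^n(C)$ of degree $\Delta$. Then $f_*\Gamma_n=d\,\Gamma_{n+1}$. In the product of $S$ with the space of plane cycles of degree $\Delta$, the closure of the union of the graphs of $\Gamma_n$, $n\ge n_0$, does not depend on $n_0$ for large $n_0$. On it, $\Gamma\mapsto f_*\Gamma/d$ is a finite surjective morphism, which permutes the irreducible components. After replacing $f$ by an iterate and $C$ by an image, we get an invariant component $\cY$ containing the graph of $\Gamma_0$. It has positive dimension over $S$, and its generic member has irreducible support.

Let $\cX$ be the normalization of $\{(s,\Gamma,z):(s,\Gamma)\in\cY,\ z\in\Gamma\}$. It is irreducible, and $f$ induces a finite surjective map $\hat f$ of $\cX$. The projection $\pr:\cX\to S\times\bP^2$ is proper and dominant, and $\pr\circ\hat f=f\circ\pr$.

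We claim that $\pr$ is generically finite. Otherwise a generic point $z$ lies on infinitely many generic members. On each of them $f^n$ has degree at least $d^n/\Delta$, so each contains that many points of the finite set $f^{-n}(f^n(z))$. Two members then contain the same such points, which contradicts B\'ezout's theorem for $d^n>\Delta^3$.

Let $E\subset\cX$ be the closed set of points that are not isolated in their fiber of $\pr$. Then $\pr(E)$ has codimension at least $2$. So its fibers over a dense open $S^\circ\subset S$ are finite, of bounded size. Also $\hat f^{-1}(E)\subset E$. Indeed, as $\cX$ is normal, the preimage under $\hat f$ of a curve contracted by $\pr$ has pure dimension one, and it is contracted too.

Let $s\in S^\circ(\C)$ with $C_s$ not preperiodic, and let $z\in C_s$ be preperiodic. Choose $\zeta\in\cX$ above $(s,\Gamma_{0,s},z)$. The points $\hat f^n(\zeta)$ are distinct and lie in finitely many fibers of $\pr$. So one of them lies in $E$. Hence $\zeta\in E$ and $(s,z)\in\pr(E)$.
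\end{proof}

\section{Fast ends}
\subsection{Unramified centers}
\begin{proposition}\label{fast1}
If $C$ has a fast end with $k=1$, then $\deg f^n(C)$ is bounded.
\end{proposition}
\begin{proof}
We may assume that $x\neq0$ at all $q_n$, and that $q$ is fixed or $y\ne0$ at all $q_n$. In the charts $(x,y)=(U^{-a},WU^{-b})$, the map $f$ lifts to formal maps from $(0,W_n)$ to $(0,W_{n+1})$, where $W_n^a$ is the value of $y^a/x^b$ at $q_n$. They send $U$ to $U^d$ times a unit, and their restrictions to $U=0$ are unramified. Therefore $W\circ f^n-W_n$ is a unit times $W-W_0-\psi_n(U)$, for some power series $\psi_n$.

Lift the end to the chart. On it, $W\circ f^n-W_n$ vanishes to order at least $B_n/a$, which tends to infinity. So $W$ is a power series in $U$ on this branch. The same holds for each of its images. Hence the functions on $f^n(C)$ are Laurent series in $U\circ f^n$, which has order $d^nA/N$ at $\gamma$. So $f^n:C\to f^n(C)$ has degree at least $d^n/N$, and $\deg f^n(C)\le N\deg C$.
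\end{proof}

\subsection{Superattracting centers}
\begin{proposition}\label{heightzero}
Let $(f,C)$ be defined over a number field. Let $q$ be a fixed point of $g$ of local degree $k$, where $2\le k<d$. If an end centered at $q$ satisfies $kB_n\ge A_n/N$ for all $n$, then $\bar L^2=0$.
\end{proposition}
\begin{proof}
Let $\cI$ be the set of ends with $q_n=q$ and $kB_n\ge A_n/N$ for all large $n$. Fix a place and an end $\gamma\in\cI$. We claim that the component of $\bar C\setminus\cK$ containing $\gamma$ contains only ends in $\cI$, and that $G$ is harmonic on it away from them.

Let $w$ be an affine coordinate on $\Pi$ vanishing at $q$, viewed as a function of $z$ through $\pi$. Put
\[
\mathcal U=\{|w|<\varepsilon,\ |z|>R\},\qquad\mathcal R=\mathcal U\cap\{|w|^k>M/|z|\},
\]
where $\mathcal U$ includes its points at infinity. Take $\varepsilon$ small, $M$ large, and then $R>M/\varepsilon^k$ large. By \eqref{top} and $2\le k<d$, both sets are forward invariant, and $|w\circ f|\ge c|w|^k$ on $\mathcal R$. So $k^{-j}\log|w\circ f^j|$ is bounded below at each point of $\mathcal R$.

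For large $n$, let $V_n$ be the component of $\gamma$ in $\{z\in\bar C:f^n(z)\in\mathcal U\}$. The functions $k^{-j}\log|w\circ f^{n+j}|$ are negative and subharmonic on $V_n$. Their masses at $\gamma$ are $B_{n+j}/k^j\to\infty$, so they tend to $-\infty$ on $V_n$. Hence $|w|^k\le M/|z|$ on $f^m(V_n)$ for all $m\ge n$. In particular all ends in $V_n$ belong to $\cI$. Moreover $|f^n|=R$ on $\partial V_n$, so $G=O(d^{-n})$ there. It follows that the increasing union of the $V_n$ is a component of $\bar C\setminus\cK$. On it, $G$ is locally the uniform limit of the harmonic functions $d^{-j}\log|\ell\circ\Lambda\circ f^j|$, where $\ell$ is a linear form not vanishing near $q$. This proves the claim.

Let $\cA$ be the union of these components. Then $\bar L_1=(\sum_{\cI}A_i\gamma_i,G\mathbf 1_{\cA})$ is an adelic divisor, since at almost all places $\cA$ is the union of the residue discs of the ends in $\cI$. It is semipositive, with curvature supported in $\cK$. The centers of the ends in $\cI$ are preperiodic and the curvature of $\bar L$ does not charge $\cA$, so $\bar L_1\cdot\bar L=0$. Also $\bar L_1\cdot(\bar L-\bar L_1)=0$, since $G\mathbf 1_{\cA}$ vanishes at the other ends and $G$ vanishes on $\cK$. Thus $\bar L_1^2=0$. Choose $c$ so that $\bar L-c\bar L_1$ has degree $0$. The arithmetic Hodge index theorem \cite{YZ17} gives $\bar L^2=(\bar L-c\bar L_1)^2\le0$, and \eqref{self} gives equality.
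\end{proof}

For the pluripotential theory used below we refer to \cite{GZ17}.

\begin{lemma}\label{current}
Let $T$ be a positive closed $(1,1)$-current of mass one on $\bP^2(\C)$ with continuous potentials. If $u$ is $T$-plurisubharmonic and $dd^cu\wedge T=0$, then $u\le\int u\,T^2$ everywhere.
\end{lemma}
\begin{proof}
Take $c$ such that $T^2$ does not charge $\{u=c\}$, and put $v=\max(u,c)-c$. By locality, $(T+dd^cv)\wedge T$ equals $T^2$ on $\{u>c\}$ and on $\{u<c\}$. The total masses agree, so $dd^cv\wedge T=0$. Hence $\int dv\wedge d^cv\wedge T=0$, and $vT$ is closed by the Cauchy--Schwarz inequality. It is positive and dominated by a multiple of $T$. So $vT=mT+dd^c\psi$ with $\psi$ bounded and $m=\int v\,T^2$. Then
\[
\int v^2\,T^2=\int v\,(mT+dd^c\psi)\wedge T=m^2+\int\psi\,dd^cv\wedge T=m^2.
\]
So $v$ is constant $T^2$-almost everywhere. Letting $c$ vary, the same holds for $u$. We conclude by the domination principle.
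\end{proof}

\begin{proposition}\label{fast2}
If a family has a fast end with $k\ge2$, then its generic curve is preperiodic.
\end{proposition}
\begin{proof}
Shrink $S$ so that the local degree at the center $q$ is $k$ on every fiber. The orders $B_n$ can only increase under specialization. So Proposition \ref{heightzero} applies to every $s\in S(\Qb)$. By \eqref{self} and continuity, $\cE(C_s)=0$ for all $s\in S(\C)$. Suppose that the generic curve is not preperiodic.

\smallskip\noindent\emph{Step 1. Equidistribution.}
Let $\mu_s$ be the equilibrium measure of $f_s$, and let $\mu_{n,s}$ be the normalized image under $f_s^n$ of $dd^cG|_{C_s}$. Both are continuous in $s$. We use the theorem of Yuan--Zhang \cite[Theorem 5.4.3]{YZ26}: for a nef adelic line bundle of positive geometric degree on a quasi-projective variety, the Galois orbits of all generic sequences of points of height tending to $0$ converge to one and the same probability measure.

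Pull back the Weil height by a generically finite map $S\to\bP^{\dim S}$, and let $m_S$ be the resulting limit measure on $S(\C)$. On $\bP(a,b,1)\times S$ consider the sum of this height and the canonical height of $f$. It comes from a nef adelic line bundle \cite[Theorem 6.1.1]{YZ26}. Each $C_s$ with $s$ algebraic has infinitely many small points by Zhang's inequality \cite{Zha95b}, and these equidistribute \cite{Yua08}. By a diagonal argument, $\int\mu_{n,s}\,dm_S$ is a limit of Galois orbits of small points which are generic in the total space of $f^n(C)$. In the same way $\int\mu_s\,dm_S$ is the limit measure on $\bP(a,b,1)\times S$. The total spaces of the $f^n(C)$ are distinct divisors, so a second diagonal argument gives
\[
\int\mu_{n,s}\,dm_S\longrightarrow\int\mu_s\,dm_S
\]
as measures on the product. Apply Mazur's lemma in $L^2(m_S)$ to a countable dense set of test functions. We obtain $s\in S(\C)$ such that some sequence of convex combinations of the $\mu_{n,s}$ converges to $\mu_s$. We fix this $s$ and drop it from the notation.

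\smallskip\noindent\emph{Step 2. Passing to the line at infinity.}
Let $T=dd^cG/N$. We compute on $\bP^2$, which covers $\bP(a,b,1)$ by $[X:Y:Z]\mapsto[X^a:Y^b:Z]$. There $T$ has mass one and continuous potentials. Write the normalized current of $f^n(C)$ as $T+dd^cu_n$, with $\int u_n\,T^2=0$. The function $G$ is a Green function for a multiple of $\Pi$, and it vanishes on $\supp T^2$. So by Stokes' formula, $\int u_n\,T^2-\int_\Pi u_n\,d\mu$ is a multiple of $\cE(f^n(C))=0$. Therefore $u_n|_\Pi=u_{\sigma_n}/N$, where $\sigma_n=\sum A_i\delta_{q_{n,i}}/\sum A_i$. Each $\sigma_n$ has mass at least some fixed $\alpha>0$ at $q$.

Take the convex combinations of the $u_n$ given by Step 1, and extract a limit $u$. Then $dd^cu\wedge T=0$ and $\int u\,T^2=0$, so $u\le0$ by Lemma \ref{current}. By Hartogs' lemma the suprema of these combinations tend to $0$. Hence a limit $\sigma$ of the corresponding combinations of the $\sigma_n$ satisfies $u_\sigma\le0$ and $\sigma\ge\alpha\delta_q$. By (P2) and upper semicontinuity, $u_\sigma=0$ on $\cJ$. This means that $\mu$ is the balayage of $\sigma$ onto $\cJ$. So $\mu\ge\alpha\omega_q$, where $\omega_q$ is the harmonic measure at $q$ of its Fatou component.

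The measure $\omega_q$ is invariant because $q$ is fixed, and $\mu$ is ergodic. Thus $\mu=\omega_q$. Lopes' theorem \cite{Lop86,OS11} states that if the equilibrium measure is the harmonic measure at a fixed point in the Fatou set, then this point is totally invariant. This contradicts $k<d$.
\end{proof}

\section{Degenerations}\label{degen}
In this section the family is prepared, and has a slow end and no fast end. We assume that there is a Zariski generic sequence $s_j\in S(\Qb)$ with $|C_{s_j}\cap\Prep(f_{s_j})|\to\infty$.

\subsection{A limit of places}
Embed $S$ in an affine space. For a place $v$ of the field of definition of $s_j$, put $\lambda_v=\log^+\|s_j\|_v+\varepsilon_v$, where $\varepsilon_v=1$ if $v\mid\infty$ and $\varepsilon_v=p^{-2}$ if $v\mid p$. Let $\hh_j=\sum n_v\lambda_v=h(s_j)+O(1)$. For each $r\in\cO$ there is $c_r$ such that $\log|r(s_j)|_v\le c_r\lambda_v$ for all $j,v$. Thus $r\mapsto|r(s_j)|_v^{1/\lambda_v}$ is a point of the compact metrizable space $\cV$ of multiplicative seminorms on $\cO$ with $\log|r|\le c_r$ for all $r$. Give this point the mass $n_v\lambda_v/\hh_j$. After extraction, these probability measures converge to a measure $\bm$ on $\cV$.

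By the product formula and upper semicontinuity,
\begin{equation}\label{product}
\int\log|r|\,d\bm\ge0\qquad(r\in\cO\setminus\{0\}),
\end{equation}
with equality for units. So almost every $v\in\cV$ is an absolute value. For such $v$ we view the generic pair over a field $\kk$ extending $(\cO,v)$. The constant in Lemma \ref{chow}, the upper bound for $\kappa$, and the convergence $G-H\circ\Lambda\to0$ are uniform in $v$.

\begin{lemma}\label{harm}
We have $\cE(C)=0$ almost everywhere, and $\int H(Z_{n,i})\,d\bm=0$ for all $n,i$.
\end{lemma}
\begin{proof}
The image under $\Lambda$ of a preperiodic point of $f_{s_j}$ has height $O(\hh_j)$. Fix $n$. For large $j$, Lemma \ref{interp} applies to the support of $(\Lambda\circ f^n_{s_j})_*C_{s_j}$. It gives $h(\Phi_n(s_j))\le cd^n\hh_j$, with $c$ independent of $n$. The function $\log\|\Phi_n\|$ is continuous on $\cV$, because the top form of $\Phi_n$ vanishes on no fiber. So its integral is at most $cd^n$. By Lemma \ref{chow},
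\[
\int\Big(\cE(C)+\sum A_iH(Z_i)\Big)d\bm\le0.
\]
But $\cE(C)\ge0$, and $\int H(Z_i)\,d\bm=\lim d^{-n}\int\log\|Z_{n,i}\|\,d\bm\ge0$ by \eqref{product}. So all terms vanish, and $H(Z_{n,i})=d^nH(Z_i)$.
\end{proof}

Call a function on $\cV$ \emph{admissible} if it is a finite sum of non-negative multiples of functions $\log|r|$, with $r\in\cO\setminus\{0\}$, and of real multiples of $\rho$ and the $H(Z_{n,i})$. An admissible function has non-negative integral. For example, $\kappa(q_{n,i},q_{m,j})$ is admissible when the two points are distinct.

\subsection{The dynamics at infinity}
Let $k$ be the smallest local degree among the slow ends, and let $\cI$ be the set of slow ends with this local degree. Let $\cA$ be the union of the components of $\bar C\setminus\cK$ that contain an end in $\cI$.

\begin{proposition}\label{infinity}
Almost every $v\in\cV$ is non-Archimedean of residue characteristic $0$ and satisfies:
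\begin{enumerate}
\item[(R1)] $\cE(C)=0$, and all ends in $\cA$ belong to $\cI$.
\item[(R2)] $g$ has potential good reduction. For $i\in\cI$ one has $\kappa(q_{n,i},p)=0$ whenever $p\ne q_{n,i}$ is a preimage of $q_{n+1,i}$ or one of the points $q_{m,j}$, $j\in\cI$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. Proof of (R1).}
An end $\gamma'\notin\cI$ has a fixed center $q'=[Z']$ of local degree greater than $k$, and its orders $B'_n$ tend to infinity. The functions $\log|Z'\wedge\Lambda\circ f^n|-d^nG$ are subharmonic on $\bar C\setminus\cK$, uniformly bounded above, and have mass $B_n'$ at $\gamma'$. If $\gamma_i$, $i\in\cI$, lies in the component of $\gamma'$, their values at $\gamma_i$ tend to $-\infty$. That is, $\kappa(q',q_{n,i})\to-\infty$. These functions of $v$ are admissible and uniformly bounded above. By Fatou's lemma this happens only on a null set.

\smallskip\noindent\emph{Step 2. An energy estimate.}
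From now on all sums over ends run over $\cI$. Put $A_{\cI}=\sum A_i$, $\alpha_i=A_i/A_{\cI}$ and $\sigma_n=\sum\alpha_i\delta_{q_{n,i}}$. For $t>0$ let $m_n$ be the restriction of $dd^c\max(d^nG,t)/(d^nA_{\cI})$ to $\cA$. It is a probability measure on $\{d^nG=t\}$. Put $\nu_n=(\pi\circ f^n)_*m_n$.

Let $p=[W]$ be a classical point of $\Pi$ and $\varphi=\log|W\wedge\Lambda\circ f^n|-d^nG$. Put $\theta_j=B_{n,j}/(d^nA_j)$ if $p=q_{n,j}$, and $\theta_j=0$ otherwise. Since $G$ is harmonic on $\cA$ away from the ends, Green's formula gives
\begin{equation}\label{green}
\int\varphi\,dm_n\ge\sum_j\alpha_j\lim_{\gamma_j}\big(\varphi+\theta_j(d^nG-t)\big).
\end{equation}
The omitted terms are the non-negative contributions of the affine zeros of $W\wedge\Lambda\circ f^n$. The $j$th limit equals $\log|c_j|-(1-\theta_j)H(Z_{n,j})-\theta_jt$, where $c_j$ is the leading Laurent coefficient of that function at $\gamma_j$. On $\supp m_n$ we have $|\kappa(p,\pi\circ f^n)-\varphi+H(W)-\rho|\le\eta(t)$, where $\eta(t)\to0$ as $t\to\infty$.

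Using \eqref{green} for $p\notin\supp\sigma_n$, and then continuity, we get
\begin{equation}\label{bal}
u_{\nu_n}\ge u_{\sigma_n}-\eta(t)\quad\text{on }\Pi.
\end{equation}
Using it for $W=Z_{n,i}$ and summing over $i$, we get $\int u_{\nu_n}\,d\sigma_n\ge\Psi_n-c(k/d)^nt-\eta(t)$, where $\Psi_n$ is admissible. Integrate \eqref{bal} against $\nu_n$ and use the symmetry of $\kappa$. This yields
\[
0\le-\int u_{\nu_n}\,d\nu_n\le-\Psi_n+c(k/d)^nt+2\eta(t).
\]
Let $t\to\infty$ with $n$, so slowly that $(k/d)^nt\to0$. The right side is non-negative and its integral over $\cV$ tends to $0$. So along a subsequence it tends to $0$ almost everywhere. At such a place $\nu_n\to\mu$, by (P1) and (P3). As $\kappa$ is upper semicontinuous and $u_\mu=0$, \eqref{bal} gives
\begin{equation}\label{sup}
\limsup_n\ \sup_\Pi u_{\sigma_n}\le0.
\end{equation}

\smallskip\noindent\emph{Step 3. A second measure.}
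Write $g^*\sigma_{n+1}=k\sigma_n+(d-k)\sigma_n'$. Then $\sigma'_n$ is a probability measure whose support is disjoint from that of $\sigma_n$. Put
\[
I_n=\int u_{\sigma_n}\,d\sigma'_n=\int u_{\sigma'_n}\,d\sigma_n.
\]
If $\ell_n=\prod(Z_{n,i}\wedge\cdot)^{A_i}$, then $\ell_{n+1}\circ F=\ell_n^k\ell'_n$, where $\ell_n'$ has coefficients in $\cO$ and $\ell'_n(Z_{n,i})\ne0$. By (P2), it follows that $I_n$ is admissible. The $I_n$ are uniformly bounded above, and $\limsup I_n\le0$ almost everywhere by \eqref{sup}. So $I_n\to0$ almost everywhere along a further subsequence.

Fix such a place. Pass to a subnet along which all atoms converge, and let $\sigma,\sigma'$ be the limits. They have finite support and rational weights, and $g^*g_*\sigma=k\sigma+(d-k)\sigma'$. Put $u=u_\sigma$ and $u'=u_{\sigma'}$. These functions are continuous. By \eqref{sup} and (P2), both $u$ and $u_{g_*\sigma}$ are non-positive with mean zero, so they vanish on $\cJ$. Hence $u'$ vanishes on $\cJ$, and $u'\le0$ by the maximum principle.

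Upper semicontinuity gives $\int u\,d\sigma'\ge\lim I_n=0$, so $u=0$ on $\supp\sigma'$. The set $\{u<0\}$ is a union of components of $\Pi\setminus\cJ$. On it $u'$ is harmonic with zero boundary values. Therefore
\begin{equation}\label{max}
\max(u,u')=0.
\end{equation}

\smallskip\noindent\emph{Step 4. Conclusion.}
Suppose that $v$ is Archimedean. Then \eqref{max} says that $\max(|\ell|,|\ell'|)=e^{DH}$, for forms $\ell,\ell'$ of some degree $D$ with the disjoint divisors $D\sigma,D\sigma'$. So $\max(|\ell\circ F|,|\ell'\circ F|)=\max(|\ell|,|\ell'|)^d$. Looking at open sets where one term dominates on each side, we see that $\ell^d$ and $\ell'^d$ are proportional to $\ell\circ F$ and $\ell'\circ F$ in some order. So $\supp\sigma\cup\supp\sigma'$ is totally invariant. Then $g^*g_*\sigma=d\sigma$ and $\sigma'=\sigma$, a contradiction.

So $v$ is non-Archimedean. Then $dd^c\max(u,u')+\mu$ has finite support, since $\sigma$ and $\sigma'$ do. By \eqref{max} and (P4), $g$ has potential good reduction and $\kappa\le0$. An admissible function that is non-positive vanishes almost everywhere. Applied to $\log|p|$ for the primes $p$, this gives residue characteristic $0$. Applied to all $I_n$ and $\kappa(q_{n,i},q_{m,j})$, it gives (R2).
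\end{proof}

\section{Non-Archimedean rigidity}
In this section $\kk$ is non-Archimedean, with ring of integers $\kk^\circ$ and residue field $\tilde\kk$ of characteristic $0$. The pair $(f,C)$ is prepared, $\cI$ is a non-empty set of slow ends with the same local degree $k$, and (R1) and (R2) hold. Choose $\gamma\in\cI$ for which $\theta=B/A$ is smallest, and put
\[
\omega=\lim_{z\to\gamma}\big(\kappa(\pi(z),q)+\theta G(z)\big).
\]

\begin{theorem}\label{rigid}
We have $\omega\le0$. If $\omega=0$, then $\cK$ is the image of the unit polydisc under an affine map. Its determinant has absolute value $|\Res F|^{-1/(d(d-1))}$ if $a=b=1$. If $a>b$, it has absolute value $|c_Pc_Q|^{-1/(d-1)}$, where $c_P,c_Q$ are the coefficients of $x^d$ in $P$ and of $y^d$ in $Q$.
\end{theorem}

\subsection{Normal coordinates}
We first make the top parts of $P,Q$ integral, with $|\Res F|=1$. If $a=b=1$, a linear change of coordinates does this by (R2). If $a>b$, scale $x$ and $y$ so that $c_P=c_Q=1$. The filled Julia set of the monic polynomial \eqref{gpoly} is then a disc of radius $1$ containing all finite critical values. It contains $0$, because $0$ is a fixed point or a critical value. So it is the unit disc, and the $c_i$ are integral. In both cases the determinant of the change is as stated in the theorem.

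If $a>b$, we next conjugate by a shear $x\mapsto x+cy$ to remove the monomial $x^{d-1}y$ from $P$. Finally we move a fixed point of $f$ to the origin. These two changes have determinant $1$. They alter $\pi$ by $O(1/|z|)$, so they do not affect the slow ends or $\omega$.

Let $R\ge1$ be minimal such that, for every $i\geq1$, the monomials of $P,Q$ whose weight is $i$ less than the top weight have coefficients of absolute value at most $R^i$. If $R=1$, then $\cK$ is the unit polydisc. So we must show that $\omega\le0$, and that $\omega=0$ forces $R=1$. Put $t_0=N\log R$. Then $\{G>t_0\}=\{|z|>R\}$, and on this set
\begin{equation}\label{near}
G=\log\|\Lambda\|,\qquad|f(z)|=|z|^d,\qquad\dist(\pi(f(z)),g(\pi(z)))\le R/|z|.
\end{equation}

\subsection{The distance to the center}
For a given $n$ we write $L=d^nG$ and $\theta_n=\theta(k/d)^n$.

\begin{lemma}\label{exact}
We have $\omega\le0$. If $\omega=0$ and $R>1$, there are $t_n\to t_0$ such that on the component $\Omega_n$ of $\{L>t_n\}\subset\bar C$ containing $\gamma$,
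\begin{equation}\label{shell}
\dist(\pi\circ f^n,q_n)=e^{-\theta_nL}.
\end{equation}
\end{lemma}
\begin{proof}
For the first claim we may increase $R$, so we assume $R>1$ throughout. By (R2) the distinct points $q_{n,i}$ are at mutual distance $1$. So $r_n=\min_i\dist(\pi\circ f^n,q_{n,i})$ is also the product of the distances to these points. By (R1), \eqref{near} and the choice of $\theta$, the function $\psi_n=\log r_n+\theta_nL$ is subharmonic on $\cA_n=\cA\cap\{L>t_0\}$, including at the ends. The maximum principle gives $\psi_n\le\theta_nt_0$, and so $r_n<1$, on $\cA_n$.

Let $U_n\subset\cA_n$ be the open set where $r_n^k>R/|f^n|$, together with the ends. It is a neighborhood of the ends because they are slow. By (R2), $\dist(g(p),q_{n+1,i})=\dist(p,q_{n,i})^k$ whenever $\dist(p,q_{n,i})<1$. With \eqref{near}, this shows that $r_{n+1}=r_n^k$ on $U_n$ and that $U_n\subset U_{n+1}$. Hence on $U_n$
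\[
\psi_n=k^{-j}\psi_{n+j}\le d^{-j}\theta_nt_0\quad\text{for all }j.
\]
So $\psi_n\le0$ on $U_n$. As $\psi_n(\gamma)=k^n\omega$, we get $\omega\le0$.

If $\omega=0$, then $\psi_n$ vanishes on the component $\Omega_n$ of $\gamma$ in $U_n$. There the inequality defining $U_n$ reads $L>t_n$, where $t_n=t_0/(1-Nk\theta_n)$. So $\Omega_n$ is a component of $\{L>t_n\}$. Being connected, it is mapped by $\pi\circ f^n$ into the residue disc of $q_n$. This gives \eqref{shell}.
\end{proof}

We now assume that $\omega=0$ and $R>1$, and let $J$ be the Jacobian determinant of $f$. Since $k<d$, the next two lemmas contradict each other, and so prove Theorem \ref{rigid}.

By (R2), the points $q_n$ are either all equal or lie in distinct residue discs. So \eqref{shell} has the following consequence for any $t_0<L_1<L_2$:
\begin{equation}\label{gauss}
\text{the sets }\pi\circ f^n\big(\Omega_n\cap\{L_1\le L\le L_2\}\big)\text{ converge to the Gauss point of }\Pi.
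\end{equation}

\subsection{A lower bound for the number of critical points}
\begin{lemma}\label{many}
There are $t_0<L_1<L_2$ and $c>0$ such that, for large $n$, the function $J\circ f^{n-1}$ has at least $cd^n$ zeros in $\Omega_n\cap\{L_1\le L\le L_2\}$, counted with multiplicity.
\end{lemma}
\begin{proof}
Choose $\alpha$ with $|\alpha|=R$, and put $D(x,y)=(\alpha^ax,\alpha^by)$. The map $D^{-d}\circ f\circ D=(P_1,Q_1)$ is integral and has the same top part as $f$. Its reduction $(\tilde P,\tilde Q)$ fixes $0$. By the minimality of $R$, it is not weighted homogeneous. Let $J_1$ and $\tilde J$ be the Jacobians of these two maps.

Put $X=P_1^b$ and $\lambda=Q_1^a/P_1^b$, and use the same letters for their reductions. Let $\bar\Gamma$ be the normal projective curve over $\tilde\kk(\lambda)$ with function field $\tilde\kk(x,y)$, and let $\Gamma\subset\bar\Gamma$ be the locus where $X\ne0,\infty$. The ring of $\Gamma$ is the localization of $\tilde\kk[x,y]$ at the non-zero forms in $(\tilde P^b,\tilde Q^a)$.

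\smallskip\noindent\emph{Step 1. $\tilde J$ has a zero on $\Gamma$.}
Otherwise $(\tilde P,\tilde Q)$ maps each component of its critical curve to a curve invariant under the vector field $ax\partial_x+by\partial_y$. The lift $\xi$ of this field, defined by $\xi\tilde P=a\tilde P$ and $\xi\tilde Q=b\tilde Q$, is then regular in codimension one, and so is polynomial. Comparing weighted degrees and top parts gives
\[
d\cdot\xi=(ax+p(y))\partial_x+(by+\beta)\partial_y,
\]
where $\beta$ is a constant and $p$ has weight less than $a$. As $\xi$ preserves the ideal $(\tilde P,\tilde Q)$, it vanishes at the isolated zero $0$. So $\beta=p(0)=0$.

If $a=b=1$, this gives $p=0$. If $a>b$, the coefficient of $x^{d-1}$ in $\tilde P$ is a constant, by our normalization. Comparing coefficients of $x^{d-1}$ in $\xi\tilde P=a\tilde P$ shows that $p$ is constant, so again $p=0$. Then $\tilde P,\tilde Q$ are weighted homogeneous, a contradiction.

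\smallskip\noindent\emph{Step 2. A test function.}
Removing from $\bar\Gamma$ the zeros of $\tilde J$ in $\Gamma$ leaves an affine curve. So there is a regular function $\tilde\phi$ on it which equals $0$ at all points above $X=0$ and $1$ at all points above $X=\infty$. Lift it to $\phi=\phi_0/(J_1^m\phi_1)$, where $\phi_0\in\kk^\circ[x,y]$ and $\phi_1$ is an integral form in $(P_1^b,Q_1^a)$ with non-zero reduction.

Let $W$ be the set of points of the Berkovich plane at which $\lambda$ is the Gauss point. The ring $\kk^\circ[x,y]$ is finite and flat over $\kk^\circ[X,\lambda X]$, so characteristic polynomials commute with reduction. The non-leading coefficients of the characteristic polynomial of $\phi$ are therefore quotients $E'/E$ of integral polynomials in $X,\lambda$, where $\tilde E\ne0$ and $\tilde E'/\tilde E$ vanishes at $X=0$.

On $W$, for $|X|<1$ close to $1$, an integral polynomial with non-zero reduction has absolute value $|X|^i$, where $i$ is the order of its reduction at $X=0$. One with zero reduction is bounded by a constant less than $1$. So $|E'/E|<1$, and hence $|\phi|<1$. The same argument applies to $\phi-1$ for $|X|>1$. Thus for some small $\varepsilon\in(0,(d-1)t_0)$ we have on $W$
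\[
|\phi|<1\ \text{ if }\log|X|=-\varepsilon,\qquad|\phi-1|<1\ \text{ if }\varepsilon/2\le\log|X|\le\varepsilon,
\]
and the denominator of $\phi$ does not vanish on these two compact sets.

\smallskip\noindent\emph{Step 3. Jensen's formula.}
View $\phi$ as a function on $\Omega_n$ through $D^{-1}\circ f^{n-1}$. Then $\lambda$ becomes $\pi\circ f^n$, and $\log\max(|P_1^b|,|Q_1^a|)$ becomes $L-dt_0$. Put $L_1=dt_0-\varepsilon$ and $L_2=dt_0+\varepsilon$. By \eqref{gauss} and compactness, there is $c_0>0$ such that for large $n$ we have $\log|\phi|\le-c_0$ where $L=L_1$, and $|\phi|=1$ where $L_2-\varepsilon/2\le L\le L_2$.

Consider $M(t)=\int_{\Omega_n}\log|\phi|\,dd^c\max(L,t)$. Its second derivative is the image under $L$ of the divisor of $\phi$. It vanishes on $[L_2-\varepsilon/2,L_2]$. Also $M(L_1)\le-c_0d^n$, since the measure has mass at least $d^n$. So $\phi$ has at least $c_0d^n/(2\varepsilon)$ poles with $L_1\le L\le L_2$. By \eqref{gauss}, $\phi_1$ has no zero there for large $n$. So these poles come from zeros of $J\circ f^{n-1}$, with multiplicity multiplied by at most $m$.
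\end{proof}

\subsection{An upper bound for the number of critical points}
\begin{lemma}\label{few}
Let $t_0<L_1<L_2$. For infinitely many $n$, the function $J\circ f^{n-1}$ has $O(k^n)$ zeros in $\Omega_n\cap\{L_1\le L\le L_2\}$, counted with multiplicity.
\end{lemma}
\begin{proof}
Let $(X,Y)$ now denote coordinates on the target of $\Lambda$. Exchanging them if necessary, we may assume that $|(Y/X)(q_n)|\le1$ for infinitely many $n$. Put $w=Y/X-(Y/X)(q_n)$. Pulled back to $\Omega_n$ by $\Lambda\circ f^n$, these functions satisfy
\[
|X|=e^L,\qquad|w|=e^{-\theta_nL}.
\]

\smallskip\noindent\emph{Step 1. Local equations for the critical values.}
By \eqref{gauss}, we may ignore the components of $\{J=0\}$ on which $\pi\circ f$ is constant. On the other components consider the functions $X,w$, pulled back by $\Lambda\circ f$. For small $\eta>0$, the set $\{e^{-\eta}<|w|<1\}$ is a disjoint union of annuli in the smooth locus of the reduced critical curve, on which $X$ is a unit. Each annulus has a coordinate $T$ with
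\[
T^l=w,\qquad X^l=c\,w^i(1+\chi(T)),\qquad|\chi|<1.
\]
We can take $\eta$ independent of $n$, with the number of annuli and the integers $l\ge1$ and $i$ bounded. This is clear if $q$ is fixed. Otherwise $q_n$ eventually avoids any finite set of residue discs. Above all other residue discs the critical curve is a union of discs on which $w$ is a coordinate and $X$ is a unit.

For large $n$, each zero $z$ that we count is mapped by $f^{n-1}$ into one of these annuli. Fix an annulus, and put $m=X^lw^{-i}/c$. For a local branch $T$ of $w^{1/l}$, the function $\Theta_T=m-1-\chi(T)$ vanishes on the corresponding branch of the image of the critical curve. Along the annulus, the image of the differential of $\Lambda\circ f$ is the tangent line to that branch. So the pullback of $\Theta_T$ to the plane vanishes to order at least $2$ along the annulus. Hence, for the appropriate branch $T$,
\begin{equation}\label{double}
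\ord_z\Theta_T\ge2,\qquad\ord_z(J\circ f^{n-1})\le\deg J\cdot\ord_z\Theta_T .
\end{equation}

\smallskip\noindent\emph{Step 2. Rouch\'e's theorem.}
On $\Omega_n$ we have $|m|=e^{(l+i\theta_n)L}/|c|$, and $l+i\theta_n>0$ for large $n$. Let $V$ be the component of $\{|m-1|<1\}\subset\bar C$ containing $z$. Then $V\subset\Omega_n$, and $L$ and $|w|$ are constant on $V$. The map $m$ is finite from $V$ onto an open disc, of some degree $\delta_V$.

On $V$, $|\chi|$ is bounded by a constant less than $1$. So the analytic function $\prod_{T^l=w}\Theta_T$ has exactly $l\delta_V$ zeros in $V$. If $\delta_V=1$, then $V$ is a disc, $w$ has $l$th roots on it, and each $\Theta_T$ has a single simple zero. This contradicts \eqref{double}. Thus $\delta_V\ge2$, and the number of zeros attached to our annulus is $O(\sum_V(\delta_V-1))$.

\smallskip\noindent\emph{Step 3. The Riemann--Hurwitz formula.}
Let $\Sigma$ be the set of points of $\Omega_n$ mapped by $m$ to the Gauss point. They all have the same value of $L$. Along a direction at a point of $\Sigma$ where $|m|$ increases, $-\log|w|$ has positive integer slope. The sum of all these slopes is the total order of $w$ at the ends in $\Omega_n$, which is at most $\beta_n=k^n\sum_{\cI}B_j$. So there are at most $\beta_n$ such directions, and $|\Sigma|\le\beta_n$. By harmonicity there are also at most $\beta_n$ directions where $|m|$ decreases.

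Let $\mathfrak g$ be the genus of $\bar C$. The genera of the residue curves at the points of $\Sigma$ sum to at most $\mathfrak g$. Apply the Riemann--Hurwitz formula to the reduction of $m$ on these curves. The ramification indices $e_{\vec v}$ of the directions above $1$ satisfy
\[
\sum(e_{\vec v}-1)\le2\mathfrak g+2\beta_n.
\]
If $b_V$ directions point into $V$, then $\delta_V$ is the sum of their $b_V$ indices. The graph joining the sets $V$ to the points of $\Sigma$ along these directions has first Betti number at most $\mathfrak g$. So $\sum_V(b_V-1)\le\mathfrak g+\beta_n$. Altogether $\sum_V(\delta_V-1)\le3\mathfrak g+3\beta_n=O(k^n)$.
\end{proof}

\section{Uniform bounds on preperiodic points}
\subsection{Families with a slow end}
Call a family $(f_0,C_0)$ \emph{normalized} if the points $(0,0)$, $(1,0)$, $(0,1)$ are preperiodic and the map $s\mapsto(f_{0,s},C_{0,s})$ is generically finite.

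\begin{proposition}\label{slow}
Let $(f,C)$ be obtained from a normalized family $(f_0,C_0)$ by a linear conjugation, iteration, and passing to an image of the curve. If it is prepared, with a slow end and no fast end, then $|C_s\cap\Prep(f_s)|$ is bounded for the complex points $s$ of a dense open subset of $S$.
\end{proposition}
\begin{proof}
Containing a given number of distinct points of given orbit types is a constructible condition over $\Qb$. So it suffices to treat algebraic $s$. If the claim fails, there is a sequence $s_j$ as in Section \ref{degen}.

By Proposition \ref{infinity}, Theorem \ref{rigid} applies at almost every $v\in\cV$. If $r\in\cO$ is the leading Laurent coefficient of $Z\wedge\Lambda$ at $\gamma$, then $\omega=\log|r|+(\theta-2)H(Z)+\rho$. So $\omega$ is admissible and non-positive, and it vanishes almost everywhere.

Thus, in the coordinates of $f_0$, the set $\cK$ is almost everywhere the image of the unit polydisc under an affine map $\mathsf A_v$. Moreover $\log|\det\mathsf A_v|$ is a fixed multiple of $\log|r'|_v$ for a unit $r'$ of $\cO$, so its integral is zero. Since $\cK$ contains $(0,0)$, $(1,0)$ and $(0,1)$, it contains the unit polydisc, and $|\det\mathsf A_v|\ge1$. So almost everywhere $\cK$ is the unit polydisc, and the coefficients of $f_0$ are integral. Hence
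\[
\frac{h(f_{0,s_j})}{\hh_j}\longrightarrow\int\log^+\|f_0\|\,d\bm=0,\qquad\frac{\log2}{\hh_j}\longrightarrow\int\log^+|2|\,d\bm=0.
\]
That is, $1+h(f_{0,s_j})=o(\hh_j)$.

On the other hand, the preperiodic points of $f_{0,s_j}$ have height $O(1+h(f_{0,s_j}))$. By Lemma \ref{interp}, so does the equation of $C_{0,s_j}$. As the family is generically finite over its image, $\hh_j=O(1+h(f_{0,s_j}))$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The pairs $(f,C)$ of degrees $d$ and $\delta$ form a variety over $\mathbb Q$. By Noetherian induction it suffices to show that every family is uniform. After a finite cover, choose three non-collinear preperiodic points and move them to $(0,0)$, $(1,0)$, $(0,1)$. Replacing $S$ by its image in the space of pairs, we may assume that the family is normalized. Apply Lemma \ref{weights} to the generic fiber.

In case (3), the family is uniform by Proposition \ref{bounded}.

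In case (1), prepare the pair. Some end is then slow or fast. If there is a fast end, the generic orbit has bounded degree by Propositions \ref{fast1} and \ref{fast2}, and Proposition \ref{bounded} applies. Otherwise Proposition \ref{slow} applies.

In case (2), every $f_s$ is a split map $(P(x),Q(y))$. Suppose that at most one of $P,Q$ is conjugate to a power map or to plus or minus a Chebyshev polynomial. Then \cite[Theorem 1.4]{JY26} states that the Zariski closure of $C_s\cap\Prep(f_s)$ is a union of irreducible preperiodic subvarieties, whose number is bounded in terms of the degrees. This is the required bound.

If both $P$ and $Q$ are of this kind, then outside at most two invariant lines, $f_s$ is the quotient of a map $(u,v)\mapsto(\pm u^d,\pm v^d)$ of $\mathbb G_m^2$ by a map of degree at most $4$. Preperiodic points lift to torsion points, and torsion cosets descend to preperiodic curves. An irreducible curve in $\mathbb G_m^2$ that is not a torsion coset contains a number of torsion points bounded in terms of its degree \cite{BS02}. So the family is uniform in this case too. \qed

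\end{document}
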